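# Kähler–Einstein metrics on Fano threefolds of Picard rank two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which smooth Fano threefolds of Picard rank two admit Kähler–Einstein metrics, by settling the ten Mori–Mukai families in which this was not known. In particular, every such threefold of degree at most 24 is Kähler–Einstein. The proof bounds the singularities of Gromov–Hausdorff limits and expresses the CM degree of a degeneration through elementary stability conditions.

## 1. Introduction

Tian determined which Del Pezzo surfaces admit Kähler–Einstein metrics. Odaka, Spotti and Sun [OSS] recovered his theorem by identifying all Gromov–Hausdorff limits of these metrics. The corresponding question in dimension three is known as the Calabi problem. By [CDS, Tia], it asks which smooth Fano threefolds are K-polystable. The book [ACC] answers it for the general member of each family, but special members are much harder.

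There are 36 families of Picard rank two [MM]. The work in [ACC, CDF, CFKP, CP, DGV, Liu23, LZ, Mal, Zha] settles all of them except the following ten. Each member is the blow-up of a Fano threefold $Z$ along a smooth curve $\Gamma$. Here $Q$ is the quadric, $V_d$ is a Del Pezzo threefold of degree $d$, and $(n,p)$ denotes a curve of degree $n$ and genus $p$.

| No. | 2.5 | 2.9 | 2.10 | 2.11 | 2.12 | 2.13 | 2.14 | 2.16 | 2.17 | 2.20 |
|---|---|---|---|---|---|---|---|---|---|---|
| $Z$ | $V_3$ | $\mathbb P^3$ | $V_4$ | $V_3$ | $\mathbb P^3$ | $Q$ | $V_5$ | $V_4$ | $Q$ | $V_5$ |
| $\Gamma$ | (3,1) | (7,5) | (4,1) | (1,0) | (6,3) | (6,2) | (5,1) | (2,0) | (5,1) | (3,0) |
| $-K^3$ | 12 | 16 | 16 | 18 | 20 | 20 | 20 | 22 | 24 | 26 |

**Theorem 1.1.** *Every smooth Fano threefold in the families 2.5, 2.9, 2.10, 2.11, 2.12, 2.13, 2.14, 2.16 and 2.17 is K-stable. Every smooth member of the family 2.20 is K-semistable. It is K-polystable if and only if the orbit of $\Gamma$ under $\operatorname{Aut}(V_5)=PGL_2$ is closed in the variety of smooth twisted cubics on $V_5$.*

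This completes the Calabi problem in Picard rank two. Together with the results just cited, it gives an analogue of Tian's theorem.

**Corollary 1.2.** *Every smooth Fano threefold of Picard rank two and degree at most 24 admits a Kähler–Einstein metric.*

The bound is sharp, because the family 2.20 contains non-closed orbits. Three of the ten families are covered by the next theorem, which also settles the family 3.7.

**Theorem 1.3.** *Let $Z$ be a smooth K-semistable Fano threefold with $-K_Z=2L$. Let $X$ be its blow-up along a smooth curve cut out by two members of $|L|$. Then $X$ is K-semistable. It is K-stable if $Z$ is K-stable. It is also K-stable if $Z$ is K-polystable and all such blow-ups of $Z$ have finite automorphism group.*

For the other seven families we need to control the limits. The following theorem applies in particular to Gromov–Hausdorff limits of Kähler–Einstein threefolds [DS].

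**Theorem 1.4.** *Let $X$ be a K-polystable $\mathbb Q$-Gorenstein degeneration of smooth Fano threefolds of index one and degree at least 16. Then $X$ has compound Du Val (cDV) singularities, and $-K_X$ is very ample.*

The strategy for these seven families is as follows.

1. Place a given smooth $X$ in a family with K-semistable general fibre, and replace $X$ by the K-polystable limit. This replacement minimizes the CM degree.
2. Use Theorem 1.4 and a K3 section to extend the two extremal contractions to small modifications of the new family.
3. Express the change of CM degree through Chow heights, the CM degree of $Z$, and a flop term.
4. Bound the flop term by a log canonical threshold, and conclude that the CM degree has not decreased.

Unlike in [OSS], the limits are never classified.

The use of local volumes to control limits goes back to [OSS, LX19]. The Gorenstein property is known in degree at least 20 [LZ], and [EJP] treats a family of degree 18. In degree at least 22, Theorem 1.4 is contained in [Liu25, KLPZ]. The idea of testing nefness on a K3 section comes from [LZ]. The family 2.5 was treated in [CDF] under a restriction on its singular fibres, and the family 2.16 is studied in [KLPZ, Appendix A].

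Section 2 proves Theorem 1.4, and Section 3 collects the inequalities that we use. Sections 4 and 5 treat the two groups of families.

**Notation.** We work over $\mathbb C$. We write $H=-K_X$ and $V=H^3=2g-2$. For a prime divisor $G$ over $X$, $A(G)$ is its log discrepancy and
$$S(G)=\frac1V\int_0^\infty\operatorname{vol}(H-tG)\,dt .$$
If $X$ is K-semistable, then $A(G)\ge S(G)$. If $X$ is K-polystable, equality holds only when $\operatorname{ord}_G$ is induced by a $\mathbb C^*$-action. For these facts, for special test configurations, and for the openness and properness theorems of K-moduli theory, we refer to [Xu25].

## 2. Singularities of the Gromov–Hausdorff limits

Let $X$ be as in Theorem 1.4, so that $g\geq 9$. By [Liu18], every point satisfies
$$\widehat{\operatorname{vol}}(x,X)\ge \tfrac{27}{64}V\ge\tfrac{27}{4}.\tag{2.1}$$
If the equation of a hypersurface singularity in $\mathbb C^4$ has order $\nu$ for positive weights $w_i$, then its volume is at most $(\sum w_i-\nu)^3\nu/\prod w_i$.

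**Lemma 2.1.** *$X$ is Gorenstein.*

*Proof.* Suppose $x$ has index $r\ge2$. The index one cover $\widetilde X$ has volume at least $27r/4$ by [XZ]. A Gorenstein canonical threefold singularity which is not a hypersurface has volume at most 9 [Liu25, Theorem 1.1]. The weights $(3,3,2,2)$ give the bound $32/3$ for a hypersurface whose quadratic part has rank at most two. Any double point has volume at most 16. So either $\widetilde X$ is smooth, or $r=2$ and $\widetilde X=\{\Phi=0\}\subset\mathbb C^4$ has quadratic part of rank at least three.

The smoothing of $X$ is the quotient of an equivariant deformation of $\widetilde X$. By purity of the branch locus, the group acts freely on the nearby fibres. This is impossible if $\widetilde X$ is smooth.

In the second case, linearize the involution. It fixes no divisor on $\widetilde X$ and changes the sign of the residue form. If $\Phi$ were anti-invariant, the fixed locus would be a plane in $\widetilde X$. Hence $\Phi$ is invariant and the fixed locus is a line. The deformed equation has no zero on this line, so $\Phi$ vanishes on it. Thus $\widetilde X\cong A_1\times\mathbb C$, and $x$ has type $\frac14(1,1,0)$.

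Now equality holds in (2.1), so $X\cong\mathbb P^3/\mu_4$ by [Liu18, Theorem 3]. Along the image of a pointwise fixed line, the smoothing has the local form $\{q(x,y,z)=c_t\}/\pm1$, with $q$ a non-degenerate quadratic form. The leading term of $c_t$ in $t$ is a non-zero section of $\mathcal O_{\mathbb P^1}(4)$. Its zeros give fixed points on the nearby fibres, a contradiction. ∎

**Lemma 2.2.** *$H$ is very ample.*

*Proof.* Otherwise the anticanonical image is a rational normal scroll. It is a surface of degree $g$ if $|H|$ has base points, and a threefold doubly covered by $X$ if not (see [JR, CPS05]). Let $D$ be a general member of the pencil induced by the ruling.

In the first case $H-5D$ is effective, so $S(D)\ge5/4$. In the second case $H^2D\le2$, and $D$ is nef on a resolution of the pencil. Hence $\operatorname{vol}(H-tD)\ge V-6t$, and $S(D)\ge V/12>1$. Both cases contradict $A(D)=1$. ∎

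**Lemma 2.3.** *Every point of $X$ is cDV.*

*Proof.* Suppose $x$ is not cDV, and let $e$ be Reid's invariant [KM, Theorem 5.35]. If $e\le2$, the local volume is at most 2. So $e\ge3$. The embedding dimension is then $e+1$, whence $e\le g$. The blow-up $Y$ of $\mathfrak m_x$ is crepant, its exceptional divisor $F$ has $F^3=e$, and $H-F$ is base point free.

*Case $e\le g-1$.* Some section of $H$ vanishes to order two at $x$, so $H-2F$ is effective. Therefore
$$\int_0^\infty\operatorname{vol}(H-tF)\,dt\ge\int_0^1(V-et^3)\,dt+\int_1^2(V-e)(2-t)^3dt=V+\frac{V-2e}{4}\ge V.$$
If $G$ is a divisor over $x$ and $c=\operatorname{ord}_G\mathfrak m_x$, it follows that $A(G)\ge S(G)\ge c$. The components of $F$ have $A=1$, so equality holds and $e=g-1$.

Whenever $A(G)\le c$, we also get $\operatorname{vol}(H-ctG)=\operatorname{vol}(H-tF)$ for all $t$. Since $H-tF$ is ample for small $t>0$, this forces $F=cG$. Hence $(Y,F)$ is plt, and $F$ is a Du Val Del Pezzo surface of degree $g-1\ge8$ with $A(F)=S(F)$.

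By polystability, $\operatorname{ord}_F$ comes from a $\mathbb C^*$-action. Let $u\in H^0(X,H)$ be the section of weight zero. Then $\{u\ne0\}$ is the anticanonical cone over $F$. The cones over $\mathbb P^2$ and $\mathbb F_1$ have no smoothing [Alt]. So $F$ is a quadric, $g=9$, and $-K_F$ is divisible by two.

The nine sections of weight one define the projection of this cone to $F\subset\mathbb P^8$. Their common zeros in $\mathbb P^{10}$ form a line, which meets the cone only at $x$. So the projection is defined outside a finite subset of $X$, and it pulls $-K_F$ back to $H$. Thus $H$ is divisible by two on a general anticanonical K3 surface. On the nearby K3 surfaces it is primitive by the Lefschetz theorem, a contradiction.

*Case $e=g$.* Since $(H-F)^3=g-2$, projection from $x$ maps $X$ onto a scroll $S(a_1,a_2,a_3)$ with $\sum a_i=g-2$. The cone over this scroll is swept out by a pencil of $\mathbb P^3$'s. They cut a pencil of collinear divisors on a canonical curve section, and this pencil has degree three by Clifford's theorem. So they cut cubic surfaces $D$ on $X$. Comparing degrees, $X$ has class $3H-(g-4)D$ on the $\mathbb P^3$-bundle which resolves the cone.

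Restrict the sections of $mH-jD$ from this bundle to $X$, and sum over $j\geq1$. The leading term in $m$ gives
$$4V\cdot S(D)\ge 3\sum_{i\le j}a_ia_j-(g-2)(g-4)\ge g(g-2).$$
Thus $S(D)>1$ unless $g=9$ and $(a_1,a_2,a_3)=(3,2,2)$.

In that case, give the corresponding fibre coordinates the weights $w=(2,1,1)$. Every monomial of class $3H-5D$ has weight at least 3. By inversion of adjunction, the equation has weight exactly 3, and the induced filtration of $\mathcal O_{X,x}$ has log canonical threshold at most 1. Its $j$-th ideal has colength
$$\sum_{w\cdot\alpha<j}(a\cdot\alpha+1)-\sum_{w\cdot\alpha<j-3}(a\cdot\alpha+6)=\tfrac{23}{24}j^3+O(j^2),\qquad \alpha\in\mathbb N^3 .$$
So $\widehat{\operatorname{vol}}(x,X)\le23/4$, contradicting (2.1). ∎

This proves Theorem 1.4.

## 3. Degrees of degenerations

### 3.1. Relative degrees

Let $B$ be a smooth projective curve with a point $0$. We compare a family over $B$ with a *reference family*, which agrees with it over $B\setminus 0$ and has the smooth threefold under study as its fibre at $0$.

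**Every degree or intersection number on a total space denotes its value on the first family minus its value on the reference family.** These differences depend only on the germs at $0$. For a test configuration compactified over $\mathbb P^1$, the reference is the product, and we get the ordinary numbers.

We write $f$ for the fibre class and $H$ for the relative anticanonical class. The CM degree is $\Lambda=-H^4$. For a special test configuration it is a positive multiple of the Futaki invariant. We use two minimality properties.

**(A)** Among families of $\mathbb Q$-Fano varieties with given restriction to $B\setminus0$, one with K-semistable fibre at $0$ has minimal CM degree [Xu21]; see also [Hat].

**(B)** Let $W$ be a vector bundle on $B$, and let $\mathcal C\subset\mathbb P(W)$ be the closure of a family of curves of degree $n$. Its *height* is
$$h(\mathcal C)=\mathcal O(1)^2\cdot\mathcal C-2n\,\frac{\deg W}{\operatorname{rk}W}.$$
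If the reference curve is Chow semistable, then $h(\mathcal C)\ge0$. Indeed, an invariant of the Chow form which is a unit on the reference family is regular on the other family. For a test configuration with $h=0$, the limit is therefore semistable. If the curve is stable, the one-parameter subgroup is then scalar. If it is polystable, the limit is projectively equivalent to it.

A smooth non-degenerate curve in $\mathbb P^3$ of degree at least five without quadrisecant lines is linearly stable, and hence Chow stable. So is a curve of genus $p\ge1$ embedded by a complete linear system of degree at least $2p+1$ [Mum, §4]. A twisted cubic is Chow polystable. A plane curve $\Delta$ of degree $n$ is semistable if $(\mathbb P^2,\frac3n\Delta)$ is log canonical [Hac, §10].

### 3.2. A bound for base loci

Suppose that $\Delta$ is a boundary on the reference family which restricts to a log canonical Calabi–Yau pair on its fibre at $0$. Let $\mathcal Y$ be another model with normal fibre $Y_0$. Write $\lambda$ for the relative degree defined by $K_{\mathcal Y/B}+\Delta\equiv\lambda f$. Near $Y_0$, the pair
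$$(\mathcal Y,\ \Delta+(1-\lambda)Y_0)\tag{3.1}$$
is crepant to the reference pair with its central fibre added. So it is sub-log canonical, and in particular $\lambda\ge0$.

The following consequence is an elementary relative of the Briançon–Skoda theorem.

**Lemma 3.1.** *Let $D,D'$ be effective horizontal divisors without common components, with $D$ reduced. Suppose that $(\mathcal Y,D+\epsilon D'+(1-\lambda)Y_0)$ is sub-log canonical. Then, for every prime divisor $\Pi\subset Y_0$,*
$$\epsilon\operatorname{mult}_\Pi(D\cdot D')\le\lambda\operatorname{mult}_\Pi(D\cdot Y_0).$$

*Proof.* Since $Y_0$ is normal, $\mathcal Y$ is smooth at the generic point of $\Pi$. Pass to a transversal surface. Let $C$ be a branch of $D$, and put $n=C\cdot Y_0\ge1$. Adjunction to the normalization of $C$ gives $\epsilon\, C\cdot D'+(1-\lambda)n\le1$. Hence $\epsilon\, C\cdot D'\le\lambda n$, and we sum over the branches. ∎

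## 4. The cases with a Del Pezzo fibration

*Proof of Theorem 1.3.* Put $d=L^3$, and let $E\subset X$ be the exceptional divisor. The class $L-E$ defines a fibration over $\mathbb P^1$. Its fibres are Gorenstein Del Pezzo surfaces which are smooth along the ample curve $\Gamma$. They are therefore normal, and have Du Val or simple elliptic singularities. So for any two distinct fibres, $(X,D_1+D_2+E)$ is a log canonical Calabi–Yau pair.

Let $\mathcal Y\to\mathbb P^1$ be a small $\mathbb Q$-factorialization of a special test configuration of $X$. Use the same letters for the closures of these divisors. Define $L$ on $\mathcal Y$ by $2L=H+E$, and put $F=\frac12(D_1+D_2)$. With $\lambda\geq 0$ as in (3.1), we have
$$F\equiv L-E+\tfrac{\lambda}{2}f,\qquad F^2\equiv D_1\cdot D_2 .$$

Run the minimal model program over $\mathbb P^1$ along $P_s=H-sF$, for $0\le s\le1$. For $s<1$ this class is ample on the fibres other than $Y_0$, and $Y_0$ is irreducible. So we obtain finitely many small modifications $\mathcal Y_s$ on which $P_s$ is relatively nef. Each step is $K$-negative or $K$-trivial. Hence $(\mathcal Y_s,Y_0)$ remains plt, and (3.1) remains sub-log canonical.

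Let $\varphi(s)=P_s^4$, computed on $\mathcal Y_s$. This function is piecewise polynomial and $C^1$, with $\varphi'=-4P_s^3F$. The cycle $D_1\cdot D_2$ is vertical, so Lemma 3.1 gives
$$\varphi''(s)=12P_s^2\cdot D_1\cdot D_2\le12\lambda\,P_s^2\cdot D_1\cdot Y_0=12d\lambda .\tag{4.1}$$

On the last model $P_1=L-\frac\lambda2f$ is relatively nef. It contracts $E$ and defines a normal test configuration $\mathcal Z$ of $Z$, with $-K_{\mathcal Z/\mathbb P^1}=2L$. Thus
$$\varphi(1)=L^4-2d\lambda,\qquad -\varphi'(1)=4L^4-4d\lambda .$$
By Taylor's formula and (4.1),
$$H^4=\varphi(1)-\varphi'(1)+\int_0^1s\varphi''(s)\,ds\le5L^4 .$$
In other words,
$$\Lambda(\mathcal Y)\ge\tfrac5{16}\Lambda(\mathcal Z).\tag{4.2}$$
So $X$ is K-semistable. A special test configuration is determined by the valuation of its central fibre, so it is trivial if $\mathcal Z$ is trivial. This proves the assertion for K-stable $Z$.

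Suppose now that $Z$ is K-polystable and $\Lambda(\mathcal Y)=0$. Then $\mathcal Z$ is a product configuration. Choose $D_1,D_2$ so that their limits in $Z_0\cong Z$ are distinct members of $|L|$. Equality holds in (4.1), for either order of $D_1$ and $D_2$. If $\lambda>0$, both limits would equal $\lambda^{-1}$ times the vertical part of $D_1\cdot D_2$ on $\mathcal Z$. Hence $\lambda=0$, and that vertical part vanishes.

Therefore $\mathcal C=D_1\cap D_2\subset\mathcal Z$ is a flat family of curves of arithmetic genus one. Let $\Gamma_0$ be its central fibre. Taking residues, and using $\lambda=0$, we see that $(\mathcal C,\Gamma_0)$ is crepant birational to the plt pair $(\Gamma\times\mathbb P^1,\Gamma\times0)$. So $\Gamma_0$ is integral and birational to $\Gamma$, and hence smooth. The group $\mathbb C^*$ acts on the blow-up of $Z$ along $\Gamma_0$. By hypothesis this action is trivial, so $\mathcal Z$ is trivial. ∎

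The threefolds $V_3$ and $V_4$ are K-stable [LX19, AGP]. The threefold $V_5$ and the flag threefold are K-polystable [ACC]. All smooth members of the families 2.14 and 3.7 have finite automorphism group [CPS19]. So every smooth member of 2.5, 2.10, 2.14 and 3.7 is K-stable.

## 5. The remaining seven cases

Write $-K_Z=(k+1)L$ and $d=L^3$. In each remaining family, the class $L'=H-L=kL-E$ defines the second extremal contraction $X\to Z'$. It is either a conic bundle over $\mathbb P^2$, or the blow-up of a curve $\Gamma'\subset\mathbb P^3$ with the same degree and genus as $\Gamma$ [MM]. Put $(m_0,m_1,m_2)=(L^2H,\,LL'H,\,L'^2H)$.

| No. | 2.9 | 2.11 | 2.12 | 2.13 | 2.16 | 2.17 | 2.20 |
|---|---|---|---|---|---|---|---|
| $(k,d)$ | (3,1) | (1,3) | (3,1) | (2,2) | (1,4) | (2,2) | (1,5) |
| $Z'$ | $\mathbb P^2$ | $\mathbb P^2$ | $\mathbb P^3$ | $\mathbb P^2$ | $\mathbb P^2$ | $\mathbb P^3$ | $\mathbb P^2$ |
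| $(m_0,m_1,m_2)$ | (4,5,2) | (6,5,2) | (4,6,4) | (6,6,2) | (8,6,2) | (6,7,4) | (10,7,2) |

Let $\pi:\mathcal X\to B$ be a $\mathbb Q$-Gorenstein family whose general fibre belongs to one of these families, and whose singular fibres are K-polystable. After base change, $L$ is defined on the generic fibre. Extend $E$ by closure, and normalize the classes by $(k+1)L=H+E$ and $L'=H-L$. After a further base change they are integral Weil divisor classes.

### 5.1. Extending the contractions

Let $\mathcal Y$ and $\mathcal Y'$ be the small modifications of $\mathcal X$ on which $L$ and $L'$, respectively, are ample over $\mathcal X$. They exist by [BCHM].

**Proposition 5.1.**

1. *$L$ is Cartier and relatively nef on $\mathcal Y$. It defines a contraction of $E$ to a family $\mathcal Z$ of Gorenstein $\mathbb Q$-Fano threefolds with $-K_{\mathcal Z/B}=(k+1)L$, on which $L$ is relatively very ample.*
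2. *$L'$ is Cartier and relatively nef on $\mathcal Y'$. It defines a morphism onto the projective bundle $\mathbb P(W')$, where $W'=\pi_*L'$.*
3. *In the families 2.11 and 2.16, $\mathcal Y=\mathcal Y'=\mathcal X$.*

*Proof.* We work near a singular fibre $X_0$.

*Step 1: the classes are Cartier.* The fibre $Y_0$ is normal and crepant over $X_0$, so it is cDV by Theorem 1.4. At points of codimension three, $\mathcal Y$ has terminal Gorenstein singularities. There a $\mathbb Q$-Cartier Weil divisor is Cartier [Kaw, Lemma 5.1]. At closed points we apply Grothendieck's parafactoriality theorem for complete intersections. The same argument applies to $\mathcal Y'$.

*Step 2: nefness is detected on a K3 surface.* Let $S$ be the minimal resolution of a general member of $|-K_{X_0}|$. The classes $L,L'$ pull back to $S$ from either model. By simultaneous resolution, the two pull-backs differ by reflections in $(-2)$-curves orthogonal to $H$. So they define isometric sublattices of $\operatorname{Pic}S$.

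Suppose that $L$ is not nef on $Y_0$, and contract an extremal ray of $\mathcal Y/B$ on which it is negative. This contraction is $K$-negative and small. It must contract a surface to a point. Otherwise, restricting to $Y_0$ or to the preimage of a general hyperplane would give a small $K$-negative contraction of a Gorenstein canonical threefold, which is impossible [Ben].

The contracted surface meets the anticanonical section in a curve. Since $L|_S$ is effective, we obtain a $(-2)$-curve $\delta$ with $L\delta<0$ and $H\delta>0$. The same argument applies to $L'$ on $\mathcal Y'$.

For any class $\delta$ of square $-2$, put $(x,y)=(L\delta,L'\delta)$. The Hodge index theorem gives
$$m_2x^2-2m_1xy+m_0y^2\le2(m_1^2-m_0m_2).\tag{5.1}$$

*Step 3: the class $L$.* If $x<0<x+y$, the left side of (5.1) is at least $m_2+4m_1+4m_0$. This exceeds the right side in all seven cases. So $L$ is nef.

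The base point free theorem gives $\mathcal Y\to\mathcal Z$. Its fibre $Z_0$ is klt, with $-K_{Z_0}=(k+1)L$. By [Fuj], it is $\mathbb P^3$, a quadric, or a Del Pezzo variety of degree $d\ge3$. In each case $L$ is very ample, and $Z_0$ is cut out by quadrics if $d\ge4$. This proves (1).

Thus $|L|$ maps $S$ birationally to an anticanonical divisor of $Z_0$. By Saint-Donat's theorems [SD], $\operatorname{Pic}S$ contains no isotropic class of $L$-degree one or two, and no class $D$ with $D^2=2$ and $L=2D$. If $d\ge4$, it contains no isotropic class of $L$-degree three. If $d=5$, it contains no class with $D^2=2$ and $LD=5$.

*Step 4: the class $L'$.* If $y<0<x+y$, then (5.1) leaves only $(x,y)=(2,-1)$, in the families 2.9, 2.13, 2.16, 2.17 and 2.20. The class $D=L'-\delta$ then has $D^2=m_2$ and $LD=m_1-2$.

- In 2.9, 2.13 and 2.17, the class $L-D$ is isotropic, of $L$-degree 1, 2 and 1 respectively.
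- In 2.16, the Hodge index theorem gives $L=2D$.
- In 2.20, we have $D^2=2$ and $LD=5$.

All of these were excluded in Step 3, so $L'$ is nef. The central fibre of its ample model is normal, has degree one, and has $\dim Z'+1$ sections by vanishing. It is therefore a projective space [Fuj]. This proves (2).

*Step 5: proof of (3).* If $\mathcal Y\ne\mathcal X$, then by parafactoriality $L$ fails to be Cartier along a curve. So $S$ contains a $(-2)$-curve with $x=-y>0$. In 2.11 and 2.16, (5.1) forces $x=1$. Then $L-L'+\delta$ is isotropic, of $L$-degree 2 and 3 respectively. This contradicts Step 3. ∎

### 5.2. A formula for the CM degree

From now on we use the relative degrees of Section 3. The reference family has the smooth threefold $X$ as its fibre at $0$. Put
$$r=\operatorname{rk}W',\qquad \tau=\deg W'/r,\qquad L'_0=L'-\tau f .$$

Since $Z$ is K-semistable, (A) gives
$$L^4\le0,\tag{5.2}$$
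where $L^4$ is computed on $\mathcal Z$.

Let $W=\pi_*L$. On $\mathcal Z$, the function $j\mapsto\deg\det R\pi_*(jL)$ is a polynomial with leading term $L^4j^4/24$. By vanishing and duality, it is zero at $j=0,-1,\dots,-k-1$ and invariant under $j\mapsto-k-1-j$. Therefore
$$L^4=\deg W=0\ \ (k=3),\qquad \deg W=L^4\ \ (k=2),\qquad \deg W=\tfrac12L^4\ \ (k=1).\tag{5.3}$$

On any single model, $H^4=G+G'$, where
$$G=4L^3H-3L^4+3L^2L'^2,\qquad G'=4L'^3H-3L'^4+3L^2L'^2 .$$
The modifications $\mathcal Y$ and $\mathcal Y'$ are isomorphisms outside a curve in $\mathcal X$. So $H^4$, $H^3L$ and $H^2L^2$ are the same on both. After substituting $L'=H-L$ in $G'$, the coefficient of $HL^3$ is 2 and that of $L^4$ is 0. Hence
$$H^4=G(\mathcal Y)+G'(\mathcal Y')+2\mu,\qquad \mu=(HL^3)_{\mathcal Y}-(HL^3)_{\mathcal Y'} .\tag{5.4}$$

**The first term.** Let $\mathcal C\subset\mathcal Z$ be the image of $E$, and put $a=L^2\cdot\mathcal C=-L^2E^2$. Since $L^3E=0$, we have $L^2L'^2=k^2L^4-a$ on $\mathcal Y$. Thus
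$$G(\mathcal Y)=(3k^2+4k+1)L^4-3a .$$

**The second term, when $Z'=\mathbb P^2$.** The discriminant $\Delta\subset\mathbb P(W')$ is the push-forward of $-K_{\mathcal Y'/\mathbb P(W')}^2$. It has no vertical component, because the normal threefold $Y'_0$ has smooth general fibre over $\mathbb P^2$. Its height is
$$h'=-(L-2L'_0+\tau f)^2L_0'^2 .$$
On a fibre $L^2L'=kd$ and $LL'^2=2$. Using $L_0'^3\equiv0$, we find on $\mathcal Y'$
$$L^2L'^2=-h'+(2kd-4)\tau,\qquad 4L'^3H-3L'^4=24\tau .\tag{5.5}$$

**The second term, when $Z'=\mathbb P^3$.** The exceptional divisor of $\mathcal Y'\to\mathbb P(W')$ is $E'=3L'_0-L-\tau f$. The height of $\Gamma'$ is $h'=-E'^2L_0'^2$. Using $L_0'^4=L_0'^3H=0$, we find
$$L^2L'^2=-h'+(2kd-6)\tau,\qquad 4L'^3H-3L'^4=36\tau .$$

In both cases $h'\ge0$ by (B). Indeed, the discriminant curve of $X$ is nodal of degree at least three, and $\Gamma'$ has no quadrisecants because $X$ is Fano.

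Substituting in (5.4), we obtain
$$\boxed{\ \Lambda=-(3k^2+4k+1)L^4+3a+3h'-c\,\tau-2\mu\ }\tag{5.6}$$
Here $c=12+6kd$ if $Z'=\mathbb P^2$, and $c=18+6kd$ if $Z'=\mathbb P^3$.

### 5.3. The families 2.11, 2.16 and 2.20: the double section

When $k=1$, the divisor $E\subset X$ has degree two over $\mathbb P^2$, and $K_E=-2L'|_E$. So there are two possibilities.

- $E\cong\mathbb P^1\times\mathbb P^1$, and it is branched along a smooth conic $R$.
- $E\cong\mathbb F_2$, the branch curve $R$ is a pair of distinct lines, and the negative section is contracted to their intersection point $o$.

In the second case the negative section lies in a fibre of the conic bundle and has $H$-degree $\deg\Gamma=d-2$. This is impossible for $d=5$. For $d=4$ the section is a whole smooth fibre, so $o\notin\Delta$.

**Proposition 5.2.** *In the families 2.11 and 2.16, $\Lambda\ge-5L^4\ge0$.*

*Proof.* Here $\mathcal Y=\mathcal Y'$, so (5.5) gives
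$$\Lambda=-5L^4+6h(\Delta)-12d\,\tau .$$
The dualizing class of $E$ over $\mathbb P(W')$ is the pull-back of $L'_0-2\tau f$. So the branch divisor has class $2L'_0-4\tau f$. It is the closure of the family of conics $R$ plus an effective vertical divisor, which vanishes on the reference family at $0$. Hence $-4\tau\ge h(R)$, and
$$\Lambda\ge-5L^4+h(6\Delta+3dR).$$

It remains to show that the plane curve $6\Delta+3dR$ of $X$ is semistable. This is clear if $R$ is smooth. Otherwise, since $\deg\Delta=8-d$, it suffices that $\frac38\Delta+\frac{3d}{16}R$ be log canonical.

For $d=3$, both curves are nodal and the two coefficients have sum $15/16$. For $d=4$, each line of $R$ meets $\Delta$ in a divisor of degree four avoiding $o$. So $R+\frac14\Delta$ is log canonical by inversion of adjunction. We conclude by writing the boundary as $\frac34(R+\frac14\Delta)+\frac3{16}\Delta$. ∎

### 5.4. The families 2.9, 2.12, 2.13, 2.17 and 2.20: the flop term

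**Lemma 5.3.** *Let $X$ be a smooth member of one of these five families, and let $D_1,\dots,D_r$ be the divisors of any basis of $H^0(X,L')$. Then*
$$\Big(X,\ \frac{k+1}{rk}\sum D_i+\frac1kE\Big)$$
*is a log canonical Calabi–Yau pair.*

*Proof.* Let $v$ be a divisorial valuation with log discrepancy $A$. Let $J$ be the ideal generated by the maximal minors of the differential of $X\to Z'$. The logarithmic volume form of the coordinate simplex in $Z'$ pulls back to a logarithmic form on every resolution. Hence
$$\sum v(D_i)\le A+v(J).\tag{5.7}$$

*The case $Z'=\mathbb P^2$.* At a critical point there are coordinates $(x,y,u)$ in which $J=(x,y)$ or $J=(x,uy)$. So $2v(J)\le A$. On the smooth surface $E$, either $x$ is part of a coordinate system or $(y,u)$ is a coordinate system. In both cases $J|_E$ is log canonical. Inversion of adjunction gives $v(J)+v(E)\le A$.

Together with (5.7), this proves the lemma for $k=2$ and $k=3$. For 2.20 it proves the lemma away from $E$. Near $E$ we use inversion of adjunction and the double cover of Section 5.3. We need $(\mathbb P^2,\frac12R+\frac23\sum l_i)$ to be log canonical, where $R$ is a smooth conic and the $l_i$ form a triangle. The worst case is a vertex on $R$ at which one side is tangent. There two blow-ups give log discrepancies $\frac16$ and $0$.

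*The case $Z'=\mathbb P^3$.* Now $J$ is the ideal of $E'$. For 2.12 it suffices that $v(E)\le A$ and $v(E')\le A$.

For 2.17, each ruling of $E'$ meets $E$ properly in degree two. So the intersection of these smooth surfaces has multiplicity at most two on either of them. Thus $v(E')+\frac12v(E)\le A$ and $v(E)+\frac12v(E')\le A$. These give $\frac38v(E')+\frac12v(E)\le\frac7{12}A$, which is enough by (5.7). ∎

**Lemma 5.4.** *In these five families, $\tau\le0$ and $\mu\le(k+1)(m_1-3)(-\tau)$.*

*Proof.* Choose a basis of $W'$ near $0$ which becomes a basis for the reference family after its elements are rescaled by powers of a local parameter. Apply (3.1) to the boundary of Lemma 5.3. We get $\lambda=-\frac{k+1}{k}\tau$, so $\tau\le0$.

Let $\mathfrak b$ be the base ideal of $L'$ on $\mathcal Y$. The same pair shows that $(\mathcal Y,\mathfrak b^{1+1/k},(1-\lambda)Y_0)$ is sub-log canonical. By Bertini's theorem, Lemma 3.1 applies with $\epsilon=1/k$ to two general members $D,D'$ of $|L'|$. Let $\mathfrak B$ be the part of $D\cdot D'$ supported on the base locus, and let $\mathrm{Fix}$ be the fixed part of the induced system on $Y_0$. Then
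$$\mathfrak B\le k\lambda\,\mathrm{Fix}=(k+1)(-\tau)\,\mathrm{Fix}.\tag{5.8}$$

On a common resolution, let $\ell$ and $\ell-N$ be the pull-backs of $L'$ from $\mathcal Y$ and $\mathcal Y'$. Since $L'$ is free on $\mathcal Y'$, the divisor $N$ is defined by $\mathfrak b$, and $-N^2$ pushes forward to $\mathfrak B$. Since $N$ is exceptional over both models, $H\ell^2N=H(\ell-N)^2N=0$. Also $H^2\mathfrak B=0$. Therefore
$$\mu=H\big((\ell-N)^3-\ell^3\big)=H\ell N^2=HL\cdot\mathfrak B .$$

The moving part of $|L'|$ cuts a moving curve on the K3 surface $S$. This curve has $L$-degree at least three, because $|L|$ is birational on $S$ and $S$ is not uniruled. Hence $HL\cdot\mathrm{Fix}\le m_1-3$. Since $H$ and $L$ are nef, (5.8) finishes the proof. ∎

The constants in (5.6) and Lemma 5.4 are as follows.

| No. | 2.9 | 2.12 | 2.13 | 2.17 | 2.20 |
|---|---|---|---|---|---|
| $c$ | 30 | 36 | 36 | 42 | 42 |
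| $2(k+1)(m_1-3)$ | 16 | 24 | 18 | 24 | 16 |

Thus $-c\tau-2\mu\ge0$ in every case.

Let $h$ be the height of $\mathcal C$ in its linear span. This span is $\mathbb P(W)$ for $k=2,3$, and $\mathbb P(W/W')$ for the twisted cubic. By (B), $h\ge0$. By (5.3), the difference $a-h$ equals $0$ for $k=3$, equals $\frac25(\deg\Gamma)L^4$ for $k=2$, and equals $\frac34L^4-\frac92\tau$ for 2.20. Substituting in (5.6) and using (5.2), we get the following.

**Proposition 5.5.** *In the families 2.9, 2.12, 2.13, 2.17 and 2.20,*
$$\Lambda\ge3h-5L^4\ge0 .$$

### 5.5. Proof of Theorem 1.1

By Section 4, we may assume that $X$ is a smooth member of one of the seven families.

**Semistability.** The general member of the family is K-semistable [ACC]. So $X$ is the fibre at $0$ of a smooth one-parameter family with K-semistable general fibre. After base change, complete this family over a projective curve by K-polystable fibres, and take it as the reference. Let $\mathcal X$ be obtained by replacing $X$ with the K-polystable limit. Propositions 5.2 and 5.5 give $\Lambda(\mathcal X)\ge0$.

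Suppose that $X$ is K-unstable. Choose a special test configuration with negative Futaki invariant, induced by a one-parameter subgroup $\rho$ on a Hilbert scheme. Let $\gamma(t)$ be the arc of the reference family in this Hilbert scheme. For large $n$, the arc $\rho(t)\gamma(t^n)$ tends to the central fibre of the test configuration.

This arc gives a family of $\mathbb Q$-Fano varieties. Its CM degree relative to $\gamma(t^n)$ is a positive multiple of the Futaki invariant, and so is negative. This contradicts (A) for the base change of $\mathcal X$. Hence $X$ is K-semistable.

**Polystability.** Let $\mathcal X$ now be a special test configuration with $\Lambda=0$ and K-polystable central fibre. One exists for every K-semistable $X$, and $X$ is K-polystable exactly when its central fibre is isomorphic to $X$. Propositions 5.2 and 5.5 apply to $\mathcal X$.

In 2.11 and 2.16 we get $L^4=0$. Since $Z$ is K-stable, $\mathcal Z$ is trivial. In 2.9, 2.12, 2.13 and 2.17 we get $h=0$. Since $\Gamma$ is Chow stable, $\mathcal Z\subset\mathbb P(W)$ is again trivial. In these six families $\mathcal X$ is therefore trivial, and $X$ is K-polystable. Its automorphism group is finite [CPS19], so it is K-stable.

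In 2.20 we get $L^4=h=0$. Hence $\mathcal Z$ is the product configuration given by a one-parameter subgroup of $PGL_2$, and the limit $\Gamma_0$ of $\Gamma$ is a smooth twisted cubic. The blow-up of $\mathcal Z$ along $\mathcal C$ is a special test configuration with the same valuation as $\mathcal X$, so the two coincide. Thus the K-polystable degeneration of $X$ is the blow-up of $V_5$ along $\Gamma_0$. If the orbit of $\Gamma$ is closed among smooth twisted cubics, this is $X$ itself.

Conversely, suppose the orbit is not closed. Then $X$ degenerates isotrivially to a smooth member with a larger automorphism group. That member is K-semistable by the first part, so $X$ is not K-polystable. ∎

## 6. Further discussion

The family 2.20 has exactly one smooth member with infinite automorphism group, and the identity component of that group is $\mathbb C^*$ [CPS19]. The proof shows that every member of this family without a Kähler–Einstein metric degenerates to this one. Such members exist, since $\mathbb C^*$ acts non-trivially on its deformation space.

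Proposition 5.1 also gives information on the boundary of the K-moduli spaces. In the seven families of Section 5, every Gromov–Hausdorff limit has a crepant partial resolution which maps birationally onto $\mathbb P^3$, a quadric, or a Gorenstein Del Pezzo threefold. We have not determined which of these blow-ups are K-polystable.

Picard rank one and the families 3.2, 3.6 and 3.8 are not treated here. Theorem 1.4 applies to the last two, but their rank three lattices allow more roots than (5.1) does.
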